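\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}
\title{Joinings of torus actions over arbitrary local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify joinings of torus actions on irreducible quotients of semisimple groups over local fields of any characteristic. All ergodic joinings are homogeneous up to a compact average if and only if no two of the actions have rank one and proportional Lyapunov weights.
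\end{abstract}
\maketitle

\section{Introduction}

A single diagonalizable element acting on a finite volume quotient of a semisimple group has Bernoulli factors, and therefore far too many joinings to classify. In the presence of a second, independent, commuting element one expects only algebraic joinings to survive. In this paper we determine exactly when this happens, for any number of spaces and in any characteristic.

Following Furstenberg \cite{F}, a \emph{joining} of measure preserving $\Z^d$-actions on $(X_i,m_i)$, $1\le i\le r$, is an invariant probability measure on $\prod_iX_i$ with marginals $m_i$. The product measure is the \emph{trivial} joining, and two actions with no other joining are \emph{disjoint}.

Joinings of higher rank actions were studied by Kalinin and Katok \cite{KK} on tori, and by Kalinin and Spatzier \cite{KaS} on semisimple quotients under an ergodicity assumption on one-parameter subgroups. The definitive result in characteristic zero is that of Einsiedler and Lindenstrauss \cite[Thm.~1.4]{EL19}, which extends \cite{EL07}. It says that ergodic joinings of $S$-arithmetic quotients of $\Q$-almost simple groups are algebraic, provided $d\geq2$ and $\Z^d$ maps \emph{properly} into each of the groups. Its proof combines the high entropy method, the low entropy method and Ratner's measure classification. In positive characteristic, Einsiedler, Lindenstrauss and Mohammadi \cite[Thm.~1.2]{ELM} treat two quotients of absolutely almost simple groups over one local field $k$ of characteristic at least $5$, acted on by the $k$-points of a two-dimensional split torus. We remove all of these restrictions.

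\begin{definition}
An \emph{irreducible quotient} is a space $X=\Gamma\backslash G$ of the following kind. The group $G$ is a noncompact open subgroup of finite index in a finite product $\prod_v\mathbf G_v(k_v)$, where $k_v$ is a local field and $\mathbf G_v$ is a connected, simply connected, absolutely almost simple $k_v$-group. The noncompact groups $\mathbf G_v(k_v)$ lie in $G$ and are called its \emph{simple factors}. The subgroup $\Gamma$ is a lattice, and every simple factor acts ergodically for the Haar probability measure $m_X$.
\end{definition}

We write $g.x=xg^{-1}$. The lattice need not be arithmetic or cocompact.

\begin{definition}
A \emph{torus action} on $X$ is a homomorphism $a:\Z^d\to G$ whose image is unbounded and consists of semisimple elements. Each joint eigenvalue $\chi$ of $\Ad a$ gives a \emph{Lyapunov weight} $n\mapsto\log|\chi(n)|$, viewed as a linear form on $\R^d$. We denote the span of these forms by $V(a)$ and call $\dim V(a)$ the \emph{rank} of $a$.
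\end{definition}

Thus $a$ is proper exactly when its rank is $d$. A probability measure is \emph{homogeneous} if it is concentrated on one orbit of its stabilizer. The examples in \cite[\S3]{EL19} and \cite[\S1.2]{ELM} show that compact averages of such measures have to be allowed.

\begin{definition}\label{def:almost}
An $a(\Z^d)$-invariant measure $\mu$ is \emph{almost homogeneous} if on some finite index subgroup $\Lambda\le\Z^d$ we have $a=\ell\kappa$ for commuting homomorphisms $\ell,\kappa:\Lambda\to G$, with $M=\overline{\kappa(\Lambda)}$ compact, and there is an $\ell(\Lambda)$-invariant homogeneous measure $\nu$ such that
\begin{equation}\label{eq:almost}
\mu=\frac1{[\Z^d:\Lambda]}\sum_{n\in\Z^d/\Lambda}\int_M a(n)g.\nu\,dm_M(g).
\end{equation}
\end{definition}

In characteristic zero we say, following \cite{EL19} but without requiring properness, that $a$ is of \emph{class-$\cA'$} if the following holds. The eigenvalues of $\Ad a$ on the real Lie algebra of $G$ are positive, and for each prime $p$ those on the $\Q_p$-Lie algebra are powers of a single $\lambda_p\in\Q_p^\times$ with $|\lambda_p|\neq1$.

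\begin{theorem}\label{main}
For $1\le i\le r$ let $a_i:\Z^d\to G_i$ be a torus action on an irreducible quotient $X_i=\Gamma_i\backslash G_i$, equipped with its Haar measure. The following are equivalent.
\begin{enumerate}
\item Every ergodic joining of these actions is almost homogeneous.
\item There are no indices $i\ne j$ for which $V(a_i)=V(a_j)$ is one-dimensional.
\end{enumerate}
If \textup{(2)} holds, all fields have characteristic zero and $a=(a_1,\dots,a_r)$ is of class-$\cA'$, then every ergodic joining is homogeneous.
\end{theorem}

Condition (2) holds in particular if every $a_i$ has rank at least two. So the theorem applies to $S$-arithmetic quotients over function fields with any finite set of places, including forms of $\SL_2$ and characteristics $2$ and $3$. In every characteristic the $a_i$ may have different kernels, or non-discrete images.

Simple connectedness is only a normalization. On a quotient saturated by unipotents as in \cite[Thm.~1.4]{EL19}, a finite index subgroup of the simply connected cover acts transitively, and it exhibits the space as an irreducible quotient by strong approximation. A finite index subgroup of $\Z^d$ lifts to this cover, which suffices for almost homogeneity.

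Let $H_i$ be the product of those simple factors of $G_i$ in which $a_i$ is unbounded. A bar denotes the quotient of a group by its center.

\begin{corollary}\label{cor}
Assume condition \textup{(2)}, and let $\mu$ be an ergodic joining.
\begin{enumerate}
\item If the projection of $\mu$ to $X_i\times X_j$ is trivial for all $i\neq j$, then $\mu$ is trivial.
\item If $r=2$ and $\mu$ is nontrivial, then $\bar H_1\cong\bar H_2$ as topological groups. If moreover $H_i=G_i$ for $i=1,2$, some such isomorphism makes the images of $\Gamma_1$ and $\Gamma_2$ commensurable.
\end{enumerate}
\end{corollary}

The first step of the proof needs no assumption at all on the second system.

\begin{theorem}\label{relative}
Let $a$ be a torus action of rank at least two on an irreducible quotient $X$, and let $Y$ be any ergodic $\Z^d$-action on a standard probability space. If $\mu$ is a nontrivial ergodic joining of $Y$ and $(X,m_X)$, then $h_\mu(n\mid\cB_Y)=0$ for every $n\in\Z^d$. In particular, $X$ and $Y$ are disjoint as soon as one $n\in\Z^d$ has smaller entropy on $Y$ than on $X$.
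\end{theorem}

We do not treat the groups with a unipotent radical that are also considered in \cite{EL19}, and our results are not effective.

\subsection{Outline of the proof}
As in Katok and Spatzier \cite{KS}, we work with elements close to a Lyapunov hyperplane $\ker\alpha$. We use in two ways that they are mixing on each $X_i$.

First, they make a random displacement along the corresponding coarse Lyapunov subgroup independent of the point it displaces. The Howe--Moore theorem then gives Theorem~\ref{relative} (\S\ref{sec:relative}). Second, the sets they nearly preserve are independent of a factor which, by Theorem~\ref{relative}, carries all the entropy. These sets therefore have zero entropy. This supplies the hypothesis needed for the Pinsker algebra argument of \cite{KS,KaS}, and yields a large semisimple group preserving each Pinsker component (\S\ref{sec:pinsker}). Such components were also used in \cite{ELM}.

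The proof ends with a short polynomial divergence argument (\S\ref{sec:drift}). Neither the high and low entropy methods nor any measure classification theorem is used.

\section{Notation and preliminaries}

Put $G=\prod G_i$, $X=\prod X_i$ and $A=a(\Z^d)$. For a set of indices $I$ we write $G_I,H_I,X_I,m_I$ for the corresponding products and $\pi_I$ for the projections. With $H=\prod H_i$ we have $G=H\times C$, and the projection of $A$ to $C$ is bounded. The component of $g$ in a simple factor $F$ is denoted by $g_F$.

\subsection{Simple factors and mixing}
A simple factor $F=\mathbf G_v(k_v)$ is perfect, its center is finite, and its proper normal subgroups are central. It is generated by the unipotent radicals of any two opposite proper parabolic subgroups; see \cite[I.1.5, I.2.3]{M}.

The Howe--Moore theorem \cite{HM,Ci} says that a unitary representation of $G_i$ in which no simple factor fixes a nonzero vector has matrix coefficients vanishing at infinity. The same holds for a single $F$, so a vector fixed by an unbounded subgroup of $F$ is fixed by $F$. We mostly use it in the following form.

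\begin{itemize}
\item[(HM)] Let $(x,\xi)$ be random variables, with $x$ of law $m_I$. If $g_q\in G_I$ and $\pi_i(g_q)\to\infty$ for all $i\in I$, then $(g_q.x,\xi)$ converges in law to an independent pair.
\end{itemize}
Indeed, $\E[f(g_q.x)\phi(\xi)]$ is the inner product of $f\circ g_q$ with $\E(\phi(\xi)\mid x)$.

An ergodic measure is not a nontrivial average of invariant measures. Applying this to $m_I$, first for $a(\Lambda)$ and then for $\ell(\Lambda)$, we see that in Definition~\ref{def:almost}
\begin{equation}\label{eq:marginal}
\pi_I\mu=m_I\quad\Longrightarrow\quad\pi_I\nu=m_I .
\end{equation}

\subsection{Weights}
Embed each $\mathbf G_v$ in some $\SL_N$, so that $G$ is closed in the algebra $\fM=\prod_v\Mat_N(k_v)$. Let $\theta_n$ be conjugation by $a(n)$. Sorting joint eigenvalues by absolute value gives $\fM=\bigoplus_\beta\fM^\beta$, indexed by linear forms $\beta$, with
\[
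\|\theta_n\xi\|\asymp e^{\beta(n)}\|\xi\|\quad(\xi\in\fM^\beta,\ n\in\Z^d),\qquad \fM^\beta\fM^\gamma\subset\fM^{\beta+\gamma}.
\]
From now on a \emph{weight} is a nonzero $\beta$ occurring here. The weights coming from $G_i$ span $V(a_i)$. For $b=a(n)$ we write $\beta(b)=\beta(n)$, and we call $b$ \emph{regular} if no weight vanishes on it. Let $g^\beta$ be the $\fM^\beta$-component of $g-1$, and set
\[
\fM_b^-=\bigoplus_{\beta(b)<0}\fM^\beta,\qquad \fM^{[\alpha]}=\bigoplus_{c>0}\fM^{c\alpha}.
\]
The stable group of $b$ is $G_b^-=G\cap(1+\fM_b^-)$, and the coarse Lyapunov subgroup of a weight $\alpha$ is $G^{[\alpha]}=G\cap(1+\fM^{[\alpha]})$. The group $G_b^-$ is generated by the $G^{[\alpha]}$ it contains \cite[\S21.9]{B}. Hence the groups $G_I^{[\alpha]}$ generate $H_I$.

A finite index subgroup of $A$ lies in a product of algebraic tori. So on a finite index subgroup of $\Z^d$ we can write
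\begin{equation}\label{eq:split}
a=s\kappa_0 ,
\end{equation}
where the homomorphisms $s,\kappa_0$ commute with each other and with $A$, the image of $\kappa_0$ is bounded, and $s(n)\in H$ has eigenvalues that are positive (archimedean $v$) or powers of a uniformizer (other $v$). Then $s(n)$ centralizes $\fM^0$. Thus it commutes with every element whose $A$-conjugates are bounded.

\begin{lemma}\label{wall}
Let $\alpha$ be a weight and $w\in\ker\alpha\subset\R^d$. There is a sequence $n_q\in\Z^d$ with the following properties.
\begin{enumerate}
\item $\theta_{n_q}\to\mathrm{id}$ on $\fM^{[\alpha]}$, and $a_i(n_q)\to e$ whenever $V(a_i)=\R\alpha$.
\item If $\beta(w)\ne0$, then $\beta(n_q)\to\pm\infty$ with the sign of $\beta(w)$.
\end{enumerate}
For generic $w$, therefore, $a_i(n_q)\to\infty$ whenever $V(a_i)\neq\R\alpha$.
\end{lemma}

\begin{proof}
Take $p_q\in\Z^d$ at bounded distance from $qw$. The maps $\theta_{p_q}^{\pm1}|_{\fM^{[\alpha]}}$ and the elements $a_i(p_q)$ with $V(a_i)=\R\alpha$ are bounded, so they converge along a subsequence. Use differences $p_{q'}-p_q$ in this subsequence with $q'-q\to\infty$.
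\end{proof}

\subsection{Generators and entropy}
For a partition $\cP$ and a transformation $b$, put $\cA^t=\bigvee_{j\ge t}b^{-j}\cP$. The next construction goes back to Ma\~n\'e \cite{Ma} and to Margulis and Tomanov \cite[\S9]{MT}. We include it because these sources work in characteristic zero.

\begin{lemma}\label{generator}
Let $X$ be an irreducible quotient, let $b\in A$ generate an unbounded group, and put $U=G_b^-$. There is a countable partition $\cP$ of finite $m_X$-entropy such that for a.e.\ $x$ the map $u\mapsto u.x$ is injective on $U$ and
\[
[x]_{\cA^t}=V_{x,t}.x
\]
for a bounded neighborhood $V_{x,t}$ of $e$ in $U$. As $t\to\infty$ the sets $V_{x,t}$ eventually contain any given compact set, and as $t\to-\infty$ they shrink to $\{e\}$. In particular $\cP$ is a generator.
\end{lemma}

\begin{proof}
In a chart of $X$ take cubes $Q=Q_0\supset Q_1\supset\cdots$ shrinking geometrically to a point; in non-archimedean coordinates a cube is a ball. Choose $\epsilon$ so that $g\mapsto g.x$ is injective on $\{\|g-1\|<\epsilon\}$ for all $x\in Q$. Let $D>1$ bound the norm of conjugation by $b$.

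For $x\in Q$ let $\tau(x)$ be the first return time to $Q$ plus the largest $j$ with $x\in Q_j$. This function is integrable by Kac's lemma, and it is unbounded along a.e.\ forward orbit by ergodicity. For each $j$ cut $Q$ into $e^{O(j)}$ congruent cubes, so small that two points of one cube differ by some $g$ with $\|g-1\|<\epsilon D^{-j}$. Let $\cP$ consist of $X\setminus Q$ and the intersections of $\{\tau=j\}$ with the cubes of the $j$-th subdivision. Its entropy is finite because $\tau$ is integrable.

Let $x$ be typical and $y\in[x]_{\cA^0}$. The two forward orbits visit $Q$ at the same times, and by moving to the first visit we may assume $x\in Q$. Then $y=g.x$ with $\|g-1\|<\epsilon D^{-\tau(x)}$. At the next visit the conjugate of $g$ is still $\epsilon$-close to $1$, so by injectivity it is the displacement within the new cube. Inductively,
\[
\|b^tgb^{-t}-1\|<\epsilon D^{-\tau(b^t.x)}
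\]
at every visit. Hence $b^tgb^{-t}\to e$ along a subsequence, which forces $g\in U$.

Conversely, $\|b^tub^{-t}-1\|\ll e^{-ct}\|u-1\|$ on $U$ for some $c>0$. Call a time $t$ \emph{bad} if $b^t.x\in Q$ and $\tau(b^t.x)>\eta t$, or if for some $j\le\eta t$ the point $b^t.x$ is within $e^{-ct}$ of the boundary of $Q_j$ or of a cube of the $j$-th subdivision. For small $\eta$ the probabilities of these events are summable. So a.e.\ $x$ has finitely many bad times and never hits a boundary. Thus $u.x\in[x]_{\cA^0}$ for all sufficiently small $u\in U$.

The remaining assertions follow from Poincar\'e recurrence, since $b$ contracts $U$.
\end{proof}

We use three classical facts from \cite{Ro}, none of which requires ergodicity. Here $\cP,\cP'$ are partitions of finite entropy.
\begin{itemize}
\item[(E1)] If $\cP$ is a generator, then the Pinsker $\sigma$-algebra is $\bigcap_t\cA^t$.
\item[(E2)] $H(\cP\mid\cA^1\vee\cA'^{\,t})\to H(\cP\mid\cA^1)$ as $t\to\infty$.
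\item[(E3)] A factor with trivial Pinsker $\sigma$-algebra is independent of every zero entropy factor.
\end{itemize}
For regular $b$, let $\cP_i$ be the partition of $X_i$ given by Lemma~\ref{generator}, and let $\cP_I,\cA_I^t$ be the joins over $i\in I$. The join of all $\cP_i$ is a generator for every joining. By (E1), a function measurable for the Pinsker $\sigma$-algebra of $b$ is constant along $G_b^-$-orbits within a conull set. In particular $b$ has trivial Pinsker $\sigma$-algebra, and finite positive entropy, on each $X_i$.

\section{Necessity of the rank condition}

We show that (1) implies (2) in Theorem~\ref{main}. Suppose $V(a_1)=V(a_2)=\R\alpha$. Multiplying by the remaining Haar measures preserves ergodicity, and projections preserve almost homogeneity. So we may assume $r=2$.

\subsection{Entropy of almost homogeneous joinings}
We claim that a nontrivial almost homogeneous joining $\mu$ satisfies $h_\mu(b)=h_{m_1}(b)$ for all $b\in A$.

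By \eqref{eq:marginal} the measure $\nu$ in \eqref{eq:almost} is a joining, and it is nontrivial. Let $S$ be its stabilizer. The group $N=S\cap G_2$ is compact by (HM), and $\pi_1(S)$ is open because it has a conull orbit. The semisimple element $\ell(n)$ normalizes $N$, hence acts equicontinuously on it. So $(X,\nu,\ell(n))$ is an isometric extension of a finite cover of $X_1$. Commuting compact parts do not affect entropy, and therefore
\[
h_\mu(a(n))\le h_\nu(\ell(n))=h_{m_1}(\ell(n))=h_{m_1}(a(n))\qquad(n\in\Lambda).
\]
The claim follows by taking powers.

\subsection{A counterexample}
Use \eqref{eq:split} on a finite index subgroup $\Lambda$. The element $s(n)$ depends only on $\alpha(n)$. If $\alpha(\Lambda)$ is discrete, then $s(\Lambda)$ is cyclic. Otherwise only archimedean places contribute, and $s(\Lambda)$ is dense in a one-parameter group.

Divide $X_i$ by the closure of $\pi_i\kappa_0(\Lambda)$. On the two quotients $\Lambda$ acts, through $\alpha$, by ergodic actions of $\Z$ or $\R$ with positive entropy. Fix a regular $b\in a(\Lambda)$. By Sinai's factor theorem (see \cite{OW} for flows) the two actions have a common Bernoulli factor on which $b$ has entropy $\eta$, where $0<\eta<\min_i h_{m_i}(b)$.

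The relatively independent joining of $X_1$ and $X_2$ over this factor is $\Lambda$-invariant and singular to $m_1\times m_2$. Its entropy is $h_{m_1}(b)+h_{m_2}(b)-\eta$. Average it over $\Z^d/\Lambda$. Some ergodic component of the average is a nontrivial joining of entropy greater than $h_{m_1}(b)$, and so is not almost homogeneous.

\section{Joinings with an arbitrary system --- proof of Theorem~\ref{relative}}\label{sec:relative}

In this section $X$ is a single irreducible quotient and $\mu$ is as in Theorem~\ref{relative}. We take $Y$ compact metric and write $\omega=(y,x)$. The group $G$ acts on $x$ only, and $T^n$ denotes the joint action of $n\in\Z^d$.

A \emph{coupling along} a closed subgroup $U\le G$ is a random pair $(\omega,g)$, with $g\in U$, such that $\omega$ and $g.\omega$ both have law $\mu$. It is \emph{trivial} if $g=e$ almost surely. Its \emph{translate} $(T^n\omega,\theta_ng)$ is again a coupling, and so is any limit in law of couplings.

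\begin{proposition}\label{coarse}
Every coupling along a coarse Lyapunov subgroup $G^{[\alpha]}$ is trivial.
\end{proposition}

\begin{proof}
Suppose $\epsilon=\mathbb P(g\ne e)>0$. Take continuous real functions $\phi$ on $Y$ and $f$ on $X$, bounded by $1$, with $\int f\,dm_X=0$. We show that $\int\phi\otimes f\,d\mu=0$, which contradicts the nontriviality of $\mu$.

Let $B\subset\Z^d$ be a cube of side $N$ on which $\alpha\ge0$. Gluing translates over their first coordinate, we obtain random variables $\omega$ and $(g_n)_{n\in B}$ such that $(\omega,g_n)$ has the law of the translate by $n$. Take $n_q$ from Lemma~\ref{wall} with $w$ generic. Since the rank is at least two, $a(n_q)\to\infty$. Put
\[
\Sigma_q=\frac1{|B|}\sum_{n\in B}1_{\{g_n\ne e\}}\,f\bigl(\theta_{n_q}(g_n)\,a(n_q).x\bigr).
\]
With $\psi(\omega')=\mathbb P(g\ne e\mid g.\omega=\omega')$, computed for the original coupling, we have
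\[
\E\bigl[\phi(T^{n_q}y)\Sigma_q\bigr]=\int(\phi\otimes f)\,\frac1{|B|}\sum_{n\in B}\psi\circ T^{-n-n_q}\,d\mu .
\]
By the mean ergodic theorem this equals $\epsilon\int\phi\otimes f\,d\mu+o(1)$ as $N\to\infty$, uniformly in $q$.

Now let $q\to\infty$. Then $\theta_{n_q}(g_n)\to g_n$, and by (HM) the point $a(n_q).x$ becomes independent of $(g_n)_{n\in B}$. Hence
\begin{equation}\label{eq:square}
\lim_q\E\,\Sigma_q^2=\frac1{|B|^2}\sum_{n,n'\in B}\E\Bigl[1_{\{g_n\ne e,\ g_{n'}\ne e\}}\bigl\langle f\circ(g_ng_{n'}^{-1}),f\bigr\rangle_{L^2(m_X)}\Bigr].
\end{equation}
By Cauchy--Schwarz it suffices to show that \eqref{eq:square} tends to $0$ as $N\to\infty$.

On $G^{[\alpha]}$ set $|g|=\max_{c>0}\|g^{c\alpha}\|^{1/c}$. Then $|\theta_ng|\asymp e^{\alpha(n)}|g|$ and $|gg'|\ll|g|+|g'|$. Fix a compact set $K\subset G^{[\alpha]}$. If $\alpha(n)\ge\alpha(n')+\sqrt N$ and $g_ng_{n'}^{-1}\in K$, then
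\[
e^{-\alpha(n)}|g_n|\ll_K e^{-\sqrt N}\bigl(1+e^{-\alpha(n')}|g_{n'}|\bigr).
\]
Up to bounded factors, each variable $e^{-\alpha(n)}|g_n|$ is distributed like $|g|$. So the probability that this inequality holds with $g_n\neq e$ tends to $0$, uniformly in $n,n'$. All but $o(|B|^2)$ pairs satisfy $|\alpha(n)-\alpha(n')|\ge\sqrt N$. Since the matrix coefficient of $f$ vanishes at infinity, \eqref{eq:square} tends to $0$.
\end{proof}

The next lemma takes the place of the product structure of leafwise measures \cite{EK}.

\begin{lemma}\label{stable}
For $b\in A$, every coupling along $G_b^-$ is trivial.
\end{lemma}

\begin{proof}
Suppose $(\omega,g)$ is nontrivial, and let $\Psi$ be the set of weights with $\mathbb P(g^\beta\ne0)>0$. As $\Psi$ lies in an open half-space, some $\alpha\in\Psi$ spans an extremal ray of the cone generated by $\Psi$. Choose $w\in\ker\alpha$ with $\beta(w)<0$ for all $\beta\in\Psi\setminus\R_{>0}\alpha$, and take $n_q$ from Lemma~\ref{wall}. Then $\theta_{n_q}g\to1+\sum_{c>0}g^{c\alpha}$ almost surely. So the translates by $n_q$ are tight, and any limit is a nontrivial coupling along $G^{[\alpha]}$. This contradicts Proposition~\ref{coarse}.
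\end{proof}

\begin{proof}[Proof of Theorem~\ref{relative}]
If $b=a(n)$ generates a bounded group, it has zero entropy on $X$ and there is nothing to prove. Otherwise take $\cP$ from Lemma~\ref{generator}. Two points chosen independently from the same conditional measure of $\mu$ over $\cB_Y\vee\cA^t$ define a coupling along $G_b^-$. By Lemma~\ref{stable} they coincide, so $\cB_Y\vee\cA^t$ separates the points of a conull set. Therefore
\[
h_\mu(n\mid\cB_Y)=H_\mu(\cP\mid\cB_Y\vee\cA^1)=0.
\]
In particular the entropy of $n$ on $X$ is at most its entropy on $Y$. The last assertion follows, since the ergodic components of a joining are joinings.
\end{proof}

Intersecting these conull sets over all $t$ gives a Borel set $E\subset Y\times X$ with
\begin{equation}\label{eq:E}
\mu(E)=1,\qquad u.E\cap E=\emptyset\quad\text{for all }u\in G_b^-\setminus\{e\}.
\end{equation}

\section{Invariance of the Pinsker components}\label{sec:pinsker}

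Let $\mu$ be an ergodic joining of $X_1,\dots,X_r$, and assume condition (2) of Theorem~\ref{main}. Let $\Pi$ be the intersection of the Pinsker $\sigma$-algebras of all regular $b\in A$. It is $A$-invariant.

Call a set of indices $I$ a \emph{base} if $\pi_I\mu=m_I$ and $h_\mu(b)=h_{m_I}(b)$ for all regular $b$. If all ranks are at least two, Theorem~\ref{relative} with $Y=X_I$ shows that the bases are exactly the maximal sets $I$ with $\pi_I\mu=m_I$. In that case every index lies in a base.

\subsection{Rigid sets}
For a sequence $n_q\in\Z^d$, the \emph{rigid $\sigma$-algebra} $\cZ$ consists of the sets $B$ with $\mu(B\triangle a(n_q).B)\to0$. It is $A$-invariant, and $L^2(\cZ)$ is the space of $f$ with $f\circ a(n_q)\to f$ in $L^2(\mu)$.

\begin{lemma}\label{rigid}
If $I$ is a base and $a_i(n_q)\to\infty$ for all $i\in I$, then $\cZ\subset\Pi$.
\end{lemma}

\begin{proof}
For $B\in\cZ$ and $f\in L^2(X_I)$ of mean zero, mixing gives
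\[
\langle1_B,f\rangle=\lim_q\langle1_B,f\circ a(n_q)\rangle=0 .
\]
So $\cZ$ is independent of $X_I$. For regular $b$ it follows that
\[
h_{m_I}(b)+h_\mu(b,\cZ)\le h_\mu(b)=h_{m_I}(b)<\infty.\qedhere
\]
\end{proof}

\begin{lemma}\label{rankone}
If $R$ is the set of indices of rank one, then $\mu=\pi_{R^c}\mu\times m_R$.
\end{lemma}

\begin{proof}
We use induction on $|R|$. Let $i\in R$ with $V(a_i)=\R\alpha$, and let $(X',\mu')$ be the projection that omits $i$. By induction $\mu'=\pi_{R^c}\mu\times m_{R\setminus\{i\}}$, so $\mu'$ has a base. Condition (2) and Lemma~\ref{wall} give $n_q$ with $a_i(n_q)\to e$ and $a_j(n_q)\to\infty$ for $j\ne i$.

Let $f\in L^2(X_i)$ have mean zero. Then $f\circ a(n_q)\to f$, so the same holds for $f'=\E(f\mid\cB_{X'})$. By Lemma~\ref{rigid} for $\mu'$, the function $f'$ belongs to a zero entropy factor. By (E3), $\|f'\|^2=\langle f,f'\rangle=0$. Thus $X_i$ is independent of $X'$.
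\end{proof}

By this lemma it is enough to prove Theorem~\ref{main} and Corollary~\ref{cor} when \emph{all ranks are at least two}. We assume this from now on.

\subsection{The stabilizer of a component}

\begin{lemma}\label{dense}
Let $I$ be a base, $b$ regular, and $E\subset X$ a conull Borel set. For a.e.\ $x$ the set $\{\pi_I(g):g\in G_b^-,\ g.x\in E\}$ is dense in $\pi_I(G_b^-)$.
\end{lemma}

\begin{proof}
Let $J=I^c$, fix $s$, and put $\mathcal C_t=\cA_I^s\vee\cA_J^t$. By (E2) and the chain rule,
\[
H(\mathcal Q\mid\mathcal C_t)\to H(\mathcal Q\mid\cA_I^s)\qquad\text{for every }\mathcal Q=\textstyle\bigvee_{s'\le j<s}b^{-j}\cP_I.
\]
So $X_I$ and $\bigcap_t\mathcal C_t$ are conditionally independent over $\cA_I^s$. By the decreasing martingale theorem, $\pi_I\mu_x^{\mathcal C_t}$ converges a.e.\ to the conditional measure of $m_I$ on the $\cA_I^s$-atom of $\pi_I(x)$.

This atom is $V.\pi_I(x)$ for a bounded set $V\subset\pi_I(G_b^-)$. As $m_I$ is invariant, the limit is Haar measure on $V$. On the other hand each $\mu_x^{\mathcal C_t}$ is concentrated on $E\cap G_b^-.x$. Hence the closure of our set contains the interior of $V$. Now let $s\to\infty$.
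\end{proof}

Fix a regular element $b_0$. For a base $I$ and $j\notin I$, the joining $\pi_{I\cup\{j\}}\mu$ of $X_I$ and $X_j$ is nontrivial. Let $E_{I,j}\subset X_I\times X_j$ be the set given by \eqref{eq:E} for $b_0$.

\begin{proposition}\label{invariance}
For a.e.\ $x$, the conditional measure $\nu=\mu_x^\Pi$ and the closed group $L=\{h\in H:h.\nu=\nu\}$ satisfy the following for every base $I$.
\begin{enumerate}
\item If $g_q\in G$, $g_q.\nu\to\nu$ and $\pi_I(g_q)$ is bounded, then $g_q$ is bounded.
\item $\pi_I(L)=H_I$.
\end{enumerate}
\end{proposition}

\begin{proof}
The main point is that $\pi_I(L\cap G^{[\alpha]})$ is dense in $G_I^{[\alpha]}$ for every weight $\alpha$. Take a generic $w\in\ker\alpha$, the sequence $n_q$ of Lemma~\ref{wall}, and its rigid $\sigma$-algebra $\cZ$. By Lemma~\ref{rigid}, $\cZ\subset\Pi$.

Choose a regular $b$ with $\alpha(b)<0$ in a direction very close to $w$. A weight $\beta$ then has $\beta(b)<0$ exactly when $\beta(w)<0$ or $\beta\in\R_{>0}\alpha$. So on $\fM_b^-$ the maps $\theta_{n_q}$ converge to the projection $\mathrm{pr}$ onto $\fM^{[\alpha]}$. This defines a continuous retraction
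\[
\rho:G_b^-\to G^{[\alpha]},\qquad \rho(g)=1+\mathrm{pr}(g-1),
\]
which commutes with $\pi_I$.

\emph{Step 1: averages converging to $\mu_x^\cZ$.}
Let $P$ be a weak limit point of the unitary operators $f\mapsto f\circ a(n_q)$. We may assume, having passed to a subsequence before defining $\cZ$, that $P$ is their limit. Then the fixed space of $P$ is $L^2(\cZ)$, so $\frac1N\sum_{j=1}^NP^j\to\E(\cdot\mid\cZ)$.

Let $N_\delta$ be the set of $n$ with $\|\theta_n-\mathrm{pr}\|<\delta$ on $\fM_b^-$. As $\mathrm{pr}$ is idempotent, $n_{q_1}+\dots+n_{q_j}\in N_\delta$ when all $q_1,\dots,q_j$ are large. So every $P^j$ with $j\geq1$ is a weak limit of operators coming from $N_\delta$. Therefore $\E(\cdot\mid\cZ)$ lies in their weakly closed convex hull, which is also their strongly closed convex hull.

Apply this to a countable dense subset of $C_c(X)$, with summable errors. We obtain finitely supported probability measures $p_t$ on $N_{1/t}$ such that
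\begin{equation}\label{eq:average}
\sum_np_t(n)\,\delta_{a(n).x}\longrightarrow\mu_x^\cZ\qquad\text{for a.e.\ }x.
\end{equation}

\emph{Step 2: invariance of $\mu_x^\cZ$.}
Since $\cZ\subset\Pi$, there is a conull Borel set $E$ on which \eqref{eq:average} holds and on which $\mu_x^\cZ$ and $\mu_x^\Pi$ are constant along $G_b^-$-orbits. Suppose $g\in G_b^-$ and $x,g.x\in E$. We have $a(n)g.x=\theta_n(g)a(n).x$, and $\theta_n(g)\to\rho(g)$ uniformly on the support of $p_t$. Therefore
\[
\mu_x^\cZ=\mu_{g.x}^\cZ=\rho(g).\mu_x^\cZ .
\]
By Lemma~\ref{dense}, for a.e.\ $x$ the stabilizer $S_x$ of $\mu_x^\cZ$ in $G^{[\alpha]}$ projects densely to $G_I^{[\alpha]}$.

\emph{Step 3: invariance of $\mu_x^\Pi$.}
For typical $x$ the measure $\mu'=\mu_x^\cZ$ gives full mass to $E$, and its disintegration over the map $y\mapsto\mu_y^\Pi$ is $\int\mu_y^\Pi\,d\mu'(y)$. An element $g\in S_x$ preserves $\mu'$ and leaves this map $\mu'$-a.e.\ unchanged. By uniqueness of disintegration, $g$ preserves $\mu'$-a.e.\ $\mu_y^\Pi$. Using a countable dense subset of $S_x$, we see that all of $S_x$ preserves $\mu'$-a.e.\ $\mu_y^\Pi$. This proves the density claim, and it follows that $\pi_I(L)$ is dense in $H_I$.

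\emph{Step 4: conclusion.}
Now $\pi_I\nu$ is $H_I$-invariant for a.e.\ $x$. These measures average to the $H_I$-ergodic measure $m_I$, so $\pi_I\nu=m_I$. Since every index lies in a base, also $\pi_j\nu=m_j$ for all $j$.

If (1) failed, then along a subsequence $\pi_I(g_q)$ would converge and $\pi_j(g_q)\to\infty$ for some $j\notin I$. By (HM) this gives $\pi_{I\cup\{j\}}\nu=m_I\times m_j$. But for a.e.\ $x$ this measure gives full mass to $E_{I,j}$, which by \eqref{eq:E} is impossible for a $G_j$-invariant measure. This proves (1). In particular $\pi_I:L\to H_I$ is proper. Its image is closed and dense, which proves (2).
\end{proof}

\section{Measures invariant under a diagonal simple subgroup}\label{sec:drift}

The argument of this section is Ratner's polynomial divergence \cite{Ra}; compare \cite{E} and, in positive characteristic, \cite{EM}. Here it only has to produce a contradiction with \eqref{eq:E}. For that reason it works in every characteristic, and the group $\Delta$ below need not be algebraic.

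\begin{proposition}\label{drift}
Let $X$ be a product of irreducible quotients, with group $G=F'\times F\times G''$, where $F'$ and $F$ are simple factors. Let $\Delta\le F'\times F$ be a closed subgroup that projects onto both factors with finite kernels, and let $\nu$ be a $\Delta$-invariant probability measure on $X$. Suppose $u_0.E\cap E=\emptyset$ for some $u_0\in F$ and some $\nu$-conull Borel set $E$. Then $\nu$ is concentrated on countably many orbits of $\Delta\times G''$.
\end{proposition}

\begin{proof}
The finite central group $N=\Delta\cap F'$ preserves $\nu$. Replace $E$ by $\bigcap_{z\in N}z.E$ and divide $X$ by $N$. Then $F\cong\Delta/N$ acts on $X$, and we denote this action by $f\star x$.

Write $F=\mathbf G(k)$. The conjugates of a nontrivial $k$-homomorphism $\mathbb G_a\to\mathbf G$ generate $F$. By noetherianity there is a finite family $\mathcal U$ of such homomorphisms $u:k\to F$ whose common centralizer in $F$ is the center.

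\emph{Typical points.}
Call $x$ \emph{typical} if for each $u\in\mathcal U$ the averages of $\delta_{u(t)\star x}$ over $|t|\le T$ converge, as $T\to\infty$, to a $\Delta$-invariant probability measure $\nu_{u,x}$ with $\nu_{u,x}(E)=1$. The groups $u(k)$ and $F$ have the same invariant vectors in $L^2(\nu)$. So by the pointwise ergodic theorem a.e.\ point is typical. We claim:
\begin{equation}\label{eq:claim}
\parbox{0.8\textwidth}{if $\psi\in F$ is noncentral and commutes with $u(k)$ for some $u\in\mathcal U$, then $x$ and $\psi.x$ are not both typical.}
\end{equation}
Otherwise $\nu_{u,\psi.x}=\psi.\nu_{u,x}$, so $\nu_{u,x}$ is invariant under $\Delta$ and $\psi^{-1}\Delta\psi$. Its stabilizer in $F$ is then a normal subgroup containing $\psi^{-1}f\psi f^{-1}$ for all $f\in F$. Since $\bar F$ has trivial center, this stabilizer is $F$. That contradicts $u_0.E\cap E=\emptyset$.

\emph{Good sets.}
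Let $K$ be a compact set of typical points. Let $B_1$ be the set of $x$ such that, for all $u\in\mathcal U$ and $T\ge1$, we have $u(t)\star x\in K$ for at least nine tenths of the ball $|t|\le T$. Fix a compact neighborhood $O$ of $e$ in $\Delta$, and let $B$ be the set of $x$ with $\delta.x\in B_1$ for at least nine tenths of all $\delta\in O$. By the maximal inequality and Fubini's theorem, $\nu(B)\to1$ as $\nu(K)\to1$. So it suffices to show that $x,g.x\in B$ with $g$ close enough to $e$ implies $g\in\Delta\times G''$.

Suppose instead that $x_q,g_q.x_q\in B$ with $g_q\to e$ and $g_q\notin\Delta\times G''$. The map $\Delta\to F'$ is open, so $g_q=\delta_qg_q'$ with $\delta_q\to e$ in $\Delta$ and $g_q'\in F\times G''$. For large $q$ there is $\delta\in O$ such that both $\delta.x_q$ and $\delta\delta_q^{-1}g_q.x_q$ lie in $B_1$. These two points differ by $\delta g_q'\delta^{-1}$. Renaming, we may assume
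\[
x_q,\ g_q.x_q\in B_1,\qquad g_q=(e,f_q,g_q'')\to e,\qquad f_q\ne e.
\]

\emph{Divergence.}
Along a subsequence, one $u\in\mathcal U$ commutes with none of the $f_q$. The matrix polynomials $\psi_q(t)=u(t)f_qu(-t)$ are nonconstant and of bounded degree, and they tend to $1$ coefficientwise. Hence there are $T_q\in k$ with $|T_q|\to\infty$ such that, along a further subsequence, $\psi_q(T_qs)$ converges to a nonconstant polynomial $\psi(s)$ with values in $F$. These values commute with $u(k)$, because
\[
u(t)\psi(s)u(-t)=\lim_q\psi_q\bigl(T_q(s+t/T_q)\bigr)=\psi(s).
\]
Only finitely many $s$ make $\psi(s)$ central. Choose $s_q$ in the unit ball, outside a fixed small neighborhood of these points, such that both
\[
y_q=u(T_qs_q)\star x_q\quad\text{and}\quad u(T_qs_q)\star(g_q.x_q)=(e,\psi_q(T_qs_q),g_q'').y_q
\]
lie in $K$. In the limit we obtain $y,\psi(s).y\in K$ with $\psi(s)$ noncentral. This contradicts \eqref{eq:claim}.
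\end{proof}

\section{The classification --- proof of Theorem~\ref{main}}

We continue with $\mu$ as in \S\ref{sec:pinsker}. Fix a base $I$ and put $J=I^c$. Call a point \emph{$\mu$-generic} if its $A$-orbit equidistributes to $\mu$ along the cubes $[-N,N]^d$.

Choose $\nu=\mu_x^\Pi$ and $L$ as in Proposition~\ref{invariance}, with two further properties that hold for a.e.\ $x$. First, $\nu$ gives full mass to the $\mu$-generic points and to the preimages of the sets $E_{I,j}$. Second, for each $n\in\Z^d$ we have $a(tn).\nu\to\nu$ along some sequence $t\to\infty$. This is Poincar\'e recurrence for the equivariant map $x\mapsto\mu_x^\Pi$. Let $\nu'$ be an $L$-ergodic component of $\nu$ that still has the first property.

\subsection{The group $L$}
Every index lies in a base, so $\pi_j(L)=H_j$ for all $j$. The kernel of the proper surjection $L\to H_I$ is compact. Its projection to each $H_j$ is a compact normal subgroup, hence central. So each simple factor $F$ of $H_J$ determines a continuous surjective homomorphism $H_I\to\bar F$, sending $\pi_I(h)$ to $\bar h_F$ for $h\in L$.

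The images of the simple factors of $H_I$ are commuting normal subgroups of the nonabelian simple group $\bar F$. Exactly one simple factor $F'$ therefore has nontrivial image. We obtain a topological isomorphism $\varphi_F:\bar F'\to\bar F$ with
\begin{equation}\label{eq:graph}
\bar h_F=\varphi_F(\bar h_{F'})\qquad\text{for all }h\in L.
\end{equation}
Let $R_F\le G$ be the closed subgroup defined by this one equation. Since $\pi_I(L)=H_I$, we have $\bigcap_FR_F=L\,Z(H_J)\times C$, which contains $L\times C$ with finite index.

Let $F\le H_j$. As $\pi_j(L)=H_j$, no other simple factor of $H_j$ has the same partner $F'$. So if $h\in L$ and $\pi_I(h)\in F'$, then $\pi_j(h)\in F\,Z(H_j)$. Take commutators of such elements. Since $F$ and $F'$ are perfect, the closed group
\[
\Delta_F=\pi_{I\cup\{j\}}(L)\cap(F'\times F)
\]
projects onto both factors. By \eqref{eq:graph} both kernels are finite.

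\subsection{The measure $\nu'$ is homogeneous}\label{sec:hom}
Apply Proposition~\ref{drift} to $\pi_{I\cup\{j\}}\nu'$ with $\Delta_F$, the set $E_{I,j}$, and a nontrivial $u_0\in F\cap G_{b_0}^-$. It shows that $\nu'$ is concentrated on countably many orbits of each $R_F$.

Point stabilizers in $G$ are countable. So the intersection of orbits of two subgroups is a countable union of orbits of their intersection. Thus $\nu'$ is concentrated on countably many orbits of $L\times C$, and by ergodicity on one of them.

Let $\sigma$ be a probability measure on $L$ of full support. Call $y$ \emph{$\nu'$-generic} if $\frac1N\sum_{t=1}^N\sigma^{*t}*\delta_y\to\nu'$. By the pointwise ergodic theorem for Markov operators, a.e.\ point has this property. If $c\in C$ and both $y$ and $c.y$ are $\nu'$-generic, then $c.\nu'=\nu'$, because $c$ commutes with $L$.

Let $X_0$ be the set of $y$ in our $(L\times C)$-orbit such that $h.y$ is $\nu'$-generic for Haar a.e.\ $h\in L$. It is conull and $L$-invariant. If $y$ and $hc.y$ lie in $X_0$, then $h'.y$ and $ch'.y$ are both generic for some $h'\in L$, so $hc$ preserves $\nu'$. Thus $X_0$ lies in one orbit of the stabilizer of $\nu'$.

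\subsection{The group $A$ stays close to $L$}
For each simple factor $F$ of $H_J$ put
\[
\delta_F(n)=\bar a(n)_F\,\varphi_F(\bar a(n)_{F'})^{-1}\in\bar F.
\]

\begin{lemma}\label{bounded}
The set $\delta_F(\Z^d)$ is bounded.
\end{lemma}

\begin{proof}
Choose $h(n)\in L$ with the same $H_I$-component as $a(n)$, and put $g(n)=a(n)h(n)^{-1}$. Then $\pi_I(g(n))$ is bounded, $g(n).\nu=a(n).\nu$, and $\bar g(n)_F=\delta_F(n)$. By recurrence and Proposition~\ref{invariance}(1), for each $n$ the elements $\delta_F(tn)$ are bounded along some sequence $t\to\infty$.

Let $\bar F$ act on $W=\Mat_N(k_v)$ by conjugation. This embeds $\bar F$ properly in $\operatorname{End}W$. The elements $\delta_F(n)$ form the orbit of the identity under the linear $\Z^d$-action
\begin{equation}\label{eq:linear}
\xi\mapsto\bar a(n)_F\;\xi\;\varphi_F(\bar a(n)_{F'})^{-1}\qquad\text{on }\operatorname{End}W .
\end{equation}
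By the Jordan normal form, a forward orbit of a linear map is bounded if it has a bounded subsequence. So the identity has a bounded orbit under every cyclic subgroup. The vectors with this property form an invariant subspace. On it each generator of $\Z^d$ has bounded powers, so all of $\Z^d$ acts boundedly.
\end{proof}

Take $s$ from \eqref{eq:split}, defined on a finite index subgroup with basis $n_1,\dots,n_d$. Choose $\ell_1,\dots,\ell_d\in L$ with $\pi_I(\ell_t)=\pi_I(s(n_t))$. By \eqref{eq:graph} these elements commute modulo $Z(H)$.

They also commute with $A$ modulo $Z(H)$. Indeed, fix $n'\in\Z^d$. By Lemma~\ref{bounded} the conjugates of $\bar a(n')_F$ by the elements $\varphi_F(\bar a(n)_{F'})=\delta_F(n)^{-1}\bar a(n)_F$ are bounded. So $\varphi_F^{-1}(\bar a(n')_F)$ has bounded $A$-conjugates, and therefore commutes with $\bar s(n_t)_{F'}$. Now apply $\varphi_F$.

With $z=|Z(H)|$, the powers $\ell_t^z$ commute with each other and with $A$. On the lattice $\Lambda$ spanned by the $zn_t$ they define a homomorphism $\ell:\Lambda\to L$. Then $\kappa=a\ell^{-1}$ is a homomorphism commuting with $\ell$. It is bounded by \eqref{eq:split} and Lemma~\ref{bounded}.

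Since $\nu'$-a.e.\ point is $\mu$-generic,
\[
\mu=\lim_{N\to\infty}\frac1{(2N+1)^d}\sum_{n\in[-N,N]^d}a(n).\nu' .
\]
For $n\in\Lambda$ we have $a(n).\nu'=\kappa(n).\nu'$, and $\kappa(n)$ equidistributes in $M=\overline{\kappa(\Lambda)}$. So the limit is \eqref{eq:almost} for the homogeneous measure $\nu'$. This proves that (2) implies (1).

\subsection{Actions of class-$\cA'$}
In characteristic zero $\varphi_F$ is an isomorphism of real or $p$-adic Lie groups. Hence $\Ad\varphi_F(\bar a(n)_{F'})$ and $\Ad a(n)_{F'}$ are conjugate. Take for $W$ in \eqref{eq:linear} the Lie algebra of $F$ over $\R$ or $\Q_p$.

If $a$ is of class-$\cA'$, the maps \eqref{eq:linear} are diagonalizable, and $1$ is their only possible eigenvalue of absolute value one. A bounded orbit is then a fixed point, so $\delta_F\equiv e$. For the same reason the projection of $A$ to $C$ is central. Thus $A\subset L\,Z(G)$. It follows that $\mu$ is the average of $\nu'$ over the finite central group $AL\cap Z(G)$, and so $\mu$ is homogeneous. This completes the proof of Theorem~\ref{main}.

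\subsection{Proof of Corollary~\ref{cor}}
If $\mu$ is nontrivial, then $J\ne\emptyset$. Take $j\in J$, a simple factor $F\le H_j$, and its partner $F'\le H_i$. The measure $\pi_{\{i,j\}}\nu'$ is concentrated on one orbit of the closed non-open subgroup $\pi_{\{i,j\}}(R_F)$. So it is not $m_i\times m_j$, and by \eqref{eq:marginal} neither is $\pi_{\{i,j\}}\mu$. This proves (1).

If $r=2$ and $\mu$ is nontrivial, then both $\{1\}$ and $\{2\}$ are bases. So $L$ induces an isomorphism $\bar H_1\to\bar H_2$. If $C$ is trivial, then by \S\ref{sec:hom} the measure $\nu'$ is concentrated on the $L$-orbit of a point $(\Gamma_1g_1,\Gamma_2g_2)$. Hence
\[
L\cap(g_1^{-1}\Gamma_1g_1\times g_2^{-1}\Gamma_2g_2)
\]
is a lattice in $L$, and its two projections have finite index in the groups $g_i^{-1}\Gamma_ig_i$. This proves (2).

\end{document}
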